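\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\def\P{\mathbb{P}}
\def\Sym{\mathrm{Sym}}

\title{Unirationality of the Fermat quartic threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every smooth complex quartic threefold whose equation is a sum of six fourth powers of linear forms is unirational. In particular, this holds for the Fermat quartic threefold, which is unirational already over $\mathbb{Q}(\sqrt{-1})$.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

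Let $x_0,\ldots,x_5$ be homogeneous coordinates on the complex projective space $\P^5$. For a hyperplane $H\subset\P^5$, let $X_H$ be the quartic threefold cut out on $H\cong\P^4$ by
\begin{equation}
\label{equation:six}
x_0^4+x_1^4+x_2^4+x_3^4+x_4^4+x_5^4=0.
\end{equation}
If $H$ is general, then $X_H$ is smooth. The smooth threefolds $X_H$ are exactly the smooth quartic threefolds whose equations are sums of at most six fourth powers of linear forms. They depend on five moduli (see Remark~\ref{remark:moduli}). The hyperplane $x_5=0$ gives the best known of them, the \emph{Fermat quartic threefold}
\begin{equation}
\label{equation:Fermat}
x_0^4+x_1^4+x_2^4+x_3^4+x_4^4=0.
\end{equation}

In \cite{IM71}, Iskovskikh and Manin proved that no smooth complex quartic threefold is rational. Earlier, Segre had found in \cite{Segre} smooth quartic threefolds that are unirational, for instance
$$
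x_0^4+x_0x_4^3+x_1^4-6x_1^2x_2^2+x_2^4+x_3^4+x_3^3x_4=0.
$$
Together these results gave one of the first counterexamples to the L\"uroth problem. They left open

\begin{problem}
\label{problem:unirational}
Which smooth quartic threefolds are unirational?
\end{problem}

The answer is not known for a general quartic threefold, and no smooth quartic threefold is known to be non-unirational. Recent results on the same problem for other Fano threefolds, and on the weaker property of potential density of rational points, can be found in \cite{Massarenti} and \cite{CheltsovTschinkel}. For smooth quartic threefolds, potential density was proved by Harris and Tschinkel in \cite{HarrisTschinkel}.

Segre's method (see also \cite{Marchisio}) uses lines that meet a quartic threefold $X$ with multiplicity at least three at some point. At a general point of $X$ such lines are parametrized by a conic, and each of them meets $X$ in one more point. Thus, to parametrize $X$, one looks for a rational surface in $X$ over which this family of conics has a rational section. In Segre's example above, the surface is a hyperplane section with a triple point. A general threefold $X_H$ has no hyperplane sections with a triple point, and for the Fermat quartic all of them are non-rational (see Lemma~\ref{lemma:triple-points}). To the best of our knowledge, Problem~\ref{problem:unirational} was open for both of these threefolds. Our main result is

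\begin{theorem}
\label{theorem:main}
Every smooth quartic threefold $X_H$ is unirational. In particular, the Fermat quartic threefold is unirational.
\end{theorem}

This is the case $n=3$ of

\begin{theorem}
\label{theorem:rank}
Let $X\subset\P^{n+1}$ be a smooth complex quartic hypersurface of dimension $n\geqslant 3$. Suppose that its equation is a sum of $2n$ fourth powers of linear forms or, more generally, that its catalecticant form has rank at most $2n$. Then $X$ is unirational.
\end{theorem}

The catalecticant form is defined in Section~\ref{section:catalecticant}. Our proof also works over fields that are not algebraically closed. For diagonal quartics it gives

\begin{theorem}
\label{theorem:diagonal}
Let $k$ be a field of characteristic different from $2$ and $3$. Let $n\geqslant 3$, and let $X\subset\P^{n+1}$ be given by
$$
a_0x_0^4+\ldots+a_{n+1}x_{n+1}^4=0,
$$
where all $a_i\in k$ are non-zero. Suppose that
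\begin{itemize}
\item[(i)] the quadric $a_0z_0^2+\ldots+a_{n+1}z_{n+1}^2=0$ contains a line defined over $k$;
\item[(ii)] the quartic $X$ has a $k$-point such that $\sum_{i\in I}a_ix_i^4\ne 0$ for every non-empty proper subset $I\subset\{0,\ldots,n+1\}$.
\end{itemize}
Then $X$ is unirational over $k$.
\end{theorem}

For example, the threefold \eqref{equation:Fermat} is unirational over $\mathbb{Q}(\sqrt{-1})$, and the threefold
\begin{equation}
\label{equation:three-two}
x_0^4+x_1^4+x_2^4=x_3^4+x_4^4
\end{equation}
is unirational over $\mathbb{Q}$ (see Corollaries~\ref{corollary:Fermat} and~\ref{corollary:three-two}).

We use the same lines as Segre, but we need no rational surface to start with. Instead, we show that for $X_H$ the family of conics has a rational section over the whole threefold. This extends an observation of Richmond \cite{Richmond}: if $abcd$ is a square, then the two inflectional tangents to the surface $ax^4+by^4+cz^4+dw^4=0$ at a rational point are defined over the ground field. Having such a section, we can apply Segre's construction repeatedly, starting from a single point, much as one does with tangent hyperplane sections of a cubic hypersurface (see \cite{KollarCubic}). A computation of one Zariski tangent space shows that the process cannot stop until it fills up the whole quartic.

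\begin{remark}
\label{remark:general}
A general complex quartic of dimension at least five is unirational (see \cite{ConteMurre}, and cf. \cite{HMP}). Thus, Theorem~\ref{theorem:rank} is mostly of interest for threefolds and fourfolds. It does not apply to a general quartic threefold or fourfold, whose catalecticant forms have ranks $15$ and $21$, respectively.
\end{remark}

The paper is organized as follows. Section~\ref{section:catalecticant} contains the linear algebra that produces the rational section. In Section~\ref{section:asymptotic} we attach to a point of a quartic a subvariety that passes through this point, and we compute its Zariski tangent space. In Section~\ref{section:subvarieties} we derive a criterion of unirationality. We apply it in Section~\ref{section:Fermat} to prove Theorem~\ref{theorem:diagonal}, and in Section~\ref{section:sums} to prove Theorems~\ref{theorem:main} and~\ref{theorem:rank}.

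From now on, $k$ is a field of characteristic different from $2$ and $3$, and $V$ is a vector space over $k$ of dimension $n+2$, where $n\geqslant 3$. By $X$ we denote a smooth hypersurface in $\P^{n+1}=\P(V)$ given by a quartic form $F$ on $V$. A subvariety is an integral closed subscheme. It is unirational over $k$ if its function field can be embedded over $k$ into a field $k(t_1,\ldots,t_m)$ of rational functions. For a field $K\supset k$, the subscript $K$ stands for extension of scalars, and $\overline{K}$ is an algebraic closure of $K$.

\section{Catalecticant forms}
\label{section:catalecticant}

Let $\Phi$ be the symmetric four-linear form on $V$ such that $\Phi(x,x,x,x)=F(x)$. Then
\begin{multline}
\label{equation:Taylor}
F(x+ty)=F(x)+4t\Phi(x,x,x,y)+6t^2\Phi(x,x,y,y)+\\
+4t^3\Phi(x,y,y,y)+t^4F(y).
\end{multline}
The \emph{catalecticant form} of $F$ is the symmetric bilinear form $C$ on $\Sym^2(V)$ defined by
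$$
C(xy,zw)=\Phi(x,y,z,w).
$$
A subspace $N\subset\Sym^2(V)$ is \emph{isotropic} if $C(N,N)=0$.

\begin{definition}
\label{definition:c}
We denote by $c(F)$ the smallest codimension of an isotropic subspace of $\Sym^2(V)$ defined over $k$.
\end{definition}

\begin{lemma}
\label{lemma:powers}
Suppose that $F=a_1l_1^4+\ldots+a_rl_r^4$, where $a_i\in k$ and $l_i$ are linear forms on $V$. Then the rank of $C$ is at most $r$. If the form $a_1z_1^2+\ldots+a_rz_r^2$ vanishes on an $m$-dimensional subspace of $k^r$, then $c(F)\leqslant r-m$.
\end{lemma}

\begin{proof}
Consider the linear map $\varepsilon\colon\Sym^2(V)\to k^r$ given by
$$
\varepsilon(xy)=\big(l_1(x)l_1(y),\ldots,l_r(x)l_r(y)\big).
$$
The form $C$ is the pull-back of the bilinear form $\sum a_iz_iz_i^\prime$ via $\varepsilon$. This gives the first assertion. The preimage of the given $m$-dimensional subspace is isotropic and has codimension at most $r-m$, which gives the second one.
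\end{proof}

\begin{lemma}
\label{lemma:closed-field}
Suppose that $k$ is algebraically closed, and the rank of $C$ is at most $2n$. Then $c(F)\leqslant n$.
\end{lemma}

\begin{proof}
Let $r$ be the rank of $C$. The quotient of $\Sym^2(V)$ by the kernel of $C$ has an isotropic subspace of dimension $\lfloor r/2\rfloor$. Its preimage has codimension $\lceil r/2\rceil\leqslant n$.
\end{proof}

The number $c(F)$ enters our proofs only through

\begin{lemma}
\label{lemma:vector}
Suppose that $c(F)\leqslant n$. Let $K\supset k$ be a field, and let $x\in V_K$ be a non-zero vector such that $F(x)=0$. Then there is a vector $y\in V_K$ that is not a multiple of $x$ and satisfies
$$
\Phi(x,x,x,y)=\Phi(x,x,y,y)=0.
$$
\end{lemma}

\begin{proof}
Let $N\subset\Sym^2(V_K)$ be an isotropic subspace of codimension at most $n$. Put $u=x^2$, so that $C(u,u)=F(x)=0$. Let $u^\perp$ be the orthogonal of $u$ with respect to $C$. Then the subspace
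$$
N^\prime=(N\cap u^\perp)+Ku
$$
is isotropic and contains $u$. If $N\subset u^\perp$, then $N\subset N^\prime$. Otherwise $u\notin N$, and $\dim N^\prime=\dim N$. In both cases the codimension of $N^\prime$ is at most $n$.

Since $\dim V=n+2$, the subspace
$$
\big\{y\in V_K\ \big|\ xy\in N^\prime\big\}
$$
has dimension at least two. Choose a vector $y$ in it that is not a multiple of $x$. Both $x^2$ and $xy$ lie in $N^\prime$, so that
$$
\Phi(x,x,x,y)=C(x^2,xy)=0,\qquad \Phi(x,x,y,y)=C(xy,xy)=0.
$$
\end{proof}

\section{Asymptotic lines}
\label{section:asymptotic}

Let $K\supset k$ be a field, and let $P$ be a $K$-point of $X$ represented by a vector $x\in V_K$. The tangent hyperplane $\Pi_P$ to $X_K$ at $P$ is given by the linear equation $\Phi(x,x,x,y)=0$ in $y$. Choose homogeneous coordinates $z_0,\ldots,z_n$ on $\Pi_P$ such that $x=(1,0,\ldots,0)$. Then
\begin{equation}
\label{equation:tangent-section}
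F\vert_{\Pi_P}=z_0^2f_2+z_0f_3+f_4,
\end{equation}
where $f_i$ is a form of degree $i$ in $z_1,\ldots,z_n$.

The lines in $\Pi_P$ that pass through $P$ are parametrized by the space $\P^{n-1}_K$ with coordinates $z_1,\ldots,z_n$. Consider its closed subschemes
$$
Q_P=\big\{f_2=0\big\},\qquad \Lambda_P=\big\{f_2=f_3=f_4=0\big\}.
$$
The points of $Q_P$ correspond to the \emph{asymptotic lines} at $P$, that is, to the lines on which $F$ vanishes at $P$ to order at least three. The points of $\Lambda_P$ correspond to the lines through $P$ that lie in the quartic. By \eqref{equation:Taylor} and Lemma~\ref{lemma:vector}, we have

\begin{corollary}
\label{corollary:point}
If $c(F)\leqslant n$, then $Q_P$ has a $K$-point.
\end{corollary}

\begin{remark}
\label{remark:Hessian}
Let $h_x$ be the quadratic form on $V_K$ given by $h_x(y)=\Phi(x,x,y,y)$. Then $h_x(x)=0$, and $\Pi_P$ is the projectivization of the orthogonal $x^\perp$ of $x$ with respect to $h_x$. By \eqref{equation:Taylor}, the form $f_2$ is induced by $6h_x$ on $x^\perp/Kx$. In particular, if $h_x$ is non-degenerate, then so is $f_2$.
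\end{remark}

\begin{definition}
\label{definition:ordinary}
We say that the point $P$ is \emph{ordinary} if the form $f_2$ is non-degenerate and $\dim\Lambda_P\leqslant n-4$. For $n=3$, the latter condition means that $\Lambda_P$ is empty.
\end{definition}

Both conditions are open: for the second one, apply semicontinuity of the dimension of fibers to the proper morphism from the universal line on $X$ to $X$. Thus, there is a (possibly empty) open subset $X^\circ\subset X$ such that, for every $K$, the ordinary $K$-points of $X$ are exactly the $K$-points of $X^\circ$.

Denote by $\Gamma_P$ the closed subscheme of $\Pi_P$ that is given by
\begin{equation}
\label{equation:Gamma}
f_2=z_0f_3+f_4=0.
\end{equation}
It is a closed subscheme of $X_K$ by \eqref{equation:tangent-section}.

\begin{lemma}
\label{lemma:tangent-space}
The scheme $\Gamma_P$ contains $P$, and its Zariski tangent space at $P$ has dimension $n$.
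\end{lemma}

\begin{proof}
Both equations \eqref{equation:Gamma} vanish at the point $P\in\Pi_P\cong\P^n_K$ to order at least two.
\end{proof}

To make use of Lemma~\ref{lemma:tangent-space}, we have to know that $\Gamma_P$ is reduced and irreducible.

\begin{lemma}
\label{lemma:integral}
Suppose that $P$ is ordinary. Then $\Gamma_P$ is integral, and the projection from $P$ gives a birational map $\Gamma_P\dasharrow Q_P$.
\end{lemma}

\begin{proof}
Put $R=K[z_1,\ldots,z_n]/(f_2)$. Since $f_2$ is non-degenerate and $n\geqslant 3$, the ring $R$ is a graded Cohen--Macaulay domain of dimension $n-1$. Since $\dim\Lambda_P\leqslant n-4$, the ring $R/(f_3,f_4)$ has dimension at most $n-3$. Hence $f_3,f_4$ is a regular sequence in $R$. In other words, $f_3\ne 0$ in $R$, and $f_4$ is not a zero divisor modulo $f_3$.

Let $J$ be the kernel of the homomorphism of $R$-algebras from $R[z_0]$ to the field of fractions of $R$ that maps $z_0$ to $-f_4/f_3$. It is a standard fact that $J$ is generated by $z_0f_3+f_4$; let us recall the argument. Take an element
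$$
g=g_mz_0^m+\ldots+g_1z_0+g_0\in J,
$$
where $g_i\in R$. If $m=0$, then $g=0$. Suppose that $m\geqslant 1$. Substituting $z_0=-f_4/f_3$ and multiplying by $f_3^m$, we see that $g_mf_4^m$ is divisible by $f_3$. Thus $g_m=ef_3$ for some $e\in R$. The element
$$
g-ez_0^{m-1}(z_0f_3+f_4)
$$
lies in $J$ and has degree less than $m$ in $z_0$, so that we conclude by induction.

Therefore, the ring $R[z_0]/(z_0f_3+f_4)$ is a graded domain that contains $R$ and has the same field of fractions as $R$. This gives both assertions of the lemma.
\end{proof}

The inverse map $Q_P\dasharrow\Gamma_P$ sends an asymptotic line to its fourth point of intersection with the quartic. For $n=3$, the variety $\Gamma_P$ is a curve of degree eight that has multiplicity six at $P$.

A smooth quadric of positive dimension with a $K$-point is rational over $K$. Thus, Corollary~\ref{corollary:point} and Lemma~\ref{lemma:integral} give

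\begin{corollary}
\label{corollary:rational}
If $c(F)\leqslant n$ and $P$ is ordinary, then $\Gamma_P$ is rational over $K$.
\end{corollary}

\section{Unirational subvarieties}
\label{section:subvarieties}

In this section we apply the results of Section~\ref{section:asymptotic} to generic points of subvarieties of $X$.

\begin{lemma}
\label{lemma:enlarge}
Suppose that $c(F)\leqslant n$. Let $Y\ne X$ be a subvariety of $X$ that is unirational over $k$ and meets $X^\circ$. Then $Y$ is strictly contained in a subvariety $Y^\prime\subset X$ that is unirational over $k$.
\end{lemma}

\begin{proof}
Put $K=k(Y)$. The generic point of $Y$ defines a $K$-point $P$ of $X$. It is ordinary, because $Y$ meets the open set $X^\circ$. By Lemma~\ref{lemma:integral}, the scheme $\Gamma_P\subset X_K$ is integral. Let $Y^\prime$ be the closure of its image under the projection $X_K\to X$, taken with the reduced structure. Then $Y^\prime$ is a subvariety of $X$, and we have a dominant morphism $\Gamma_P\to Y^\prime$.

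By Corollary~\ref{corollary:rational}, the function field of $\Gamma_P$ is a field of rational functions $K(s_1,\ldots,s_{n-2})$. By assumption, $K$ is contained in some field $k(t_1,\ldots,t_m)$. Hence
$$
k(Y^\prime)\subset K(s_1,\ldots,s_{n-2})\subset k(t_1,\ldots,t_m,s_1,\ldots,s_{n-2}),
$$
so that $Y^\prime$ is unirational over $k$. Moreover, $Y^\prime$ contains $Y$, because $\Gamma_P$ contains $P$, and $P$ is mapped to the generic point of $Y$.

Suppose that $Y^\prime=Y$. Then the morphism $\Gamma_P\to X$ factors through $Y$, so that $\Gamma_P$ is a closed subscheme of $Y_K$. The field $K$ is separable over $k$, being a subfield of a purely transcendental extension. Thus $Y$ is smooth over $k$ at its generic point, and $Y_K$ is smooth over $K$ at $P$. Comparing Zariski tangent spaces at $P$ and using Lemma~\ref{lemma:tangent-space}, we get
$$
\dim Y=\dim T_P(Y_K)\geqslant\dim T_P(\Gamma_P)=n.
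$$
This is impossible, because $Y\ne X$.
\end{proof}

\begin{corollary}
\label{corollary:criterion}
Suppose that $c(F)\leqslant n$, and $X$ has an ordinary $k$-point. Then $X$ is unirational over $k$.
\end{corollary}

\begin{proof}
An ordinary $k$-point is a unirational subvariety that meets $X^\circ$. Starting from it and applying Lemma~\ref{lemma:enlarge} at most $n$ times, we arrive at $X$.
\end{proof}

\section{Unirationality of diagonal quartics}
\label{section:Fermat}

In this section we assume that
$$
F=a_0x_0^4+\ldots+a_{n+1}x_{n+1}^4,
$$
where all $a_i\in k$ are non-zero. Let $P=[x_0:\ldots:x_{n+1}]$ be a $k$-point of $X$, and put $\mu_i=a_ix_i^4$. Then $\mu_0+\ldots+\mu_{n+1}=0$.

\begin{lemma}
\label{lemma:diagonal-ordinary}
Suppose that $\sum_{i\in I}\mu_i\ne 0$ for every non-empty proper subset $I\subset\{0,\ldots,n+1\}$. Then $P$ is ordinary.
\end{lemma}

\begin{proof}
Taking for $I$ the subsets with one element, we see that all $x_i$ are non-zero. Hence the form
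$$
h_x(y)=\sum_{i=0}^{n+1}a_ix_i^2y_i^2
$$
is non-degenerate, and so is $f_2$ by Remark~\ref{remark:Hessian}.

To estimate the dimension of $\Lambda_P$, we work over $\overline{k}$. Every line through $P$ is spanned by $x$ and a vector $y$ with coordinates $y_i=\theta_ix_i$, where not all $\theta_i$ are equal. By \eqref{equation:Taylor}, this line lies in the quartic if and only if
\begin{equation}
\label{equation:moments}
\sum_{i=0}^{n+1}\mu_i\theta_i^m=0,\qquad m=1,2,3,4.
\end{equation}
Note that \eqref{equation:moments} also holds for $m=0$. Let $\Theta\subset\mathbb{A}^{n+2}$ be the locally closed set of solutions of \eqref{equation:moments} whose coordinates are not all equal.

We claim that every point of $\Theta$ has at least six different coordinates. Indeed, suppose that its coordinates take exactly $s$ values $\tau_1,\ldots,\tau_s$, where $2\leqslant s\leqslant 5$. Let $\nu_j$ be the sum of $\mu_i$ over all $i$ such that $\theta_i=\tau_j$. Then
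$$
\nu_1\tau_1^m+\ldots+\nu_s\tau_s^m=0
$$
for $0\leqslant m\leqslant s-1$. The Vandermonde determinant of $\tau_1,\ldots,\tau_s$ is non-zero, so that all $\nu_j$ vanish. This contradicts our assumption.

If $n=3$, then there are only five coordinates, so that $\Theta$ and $\Lambda_P$ are empty. In general, the Jacobian matrix $(m\mu_i\theta_i^{m-1})$ of \eqref{equation:moments} has rank four at every point of $\Theta$, once again by the Vandermonde determinant. Thus $\dim\Theta\leqslant n-2$. The natural map $\Theta\to\Lambda_P$ is surjective. Its fibers are two-dimensional, because the vectors $(\theta_i)$ and $(\alpha\theta_i+\beta)$ with $\alpha\ne 0$ give the same line. Hence $\dim\Lambda_P\leqslant n-4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:diagonal}]
By assumption (i), we can apply Lemma~\ref{lemma:powers} with $r=n+2$ and $m=2$. This gives $c(F)\leqslant n$. By assumption (ii) and Lemma~\ref{lemma:diagonal-ordinary}, the quartic $X$ has an ordinary $k$-point. Thus, it is unirational over $k$ by Corollary~\ref{corollary:criterion}.
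\end{proof}

\begin{corollary}
\label{corollary:Fermat}
If $k$ contains $\sqrt{-1}$, then the Fermat quartic threefold \eqref{equation:Fermat} is unirational over $k$.
\end{corollary}

\begin{proof}
The quadric $z_0^2+\ldots+z_4^2=0$ contains the line
$$
z_0-\sqrt{-1}z_1=z_2-\sqrt{-1}z_3=z_4=0.
$$
The quartic contains the point $[1:1:1:1:1+\sqrt{-1}]$, for which the numbers $\mu_i$ are $1,1,1,1,-4$. Their sums over non-empty proper subsets are $\pm 1$, $\pm 2$, $\pm 3$, and $\pm 4$. None of these vanishes in $k$.
\end{proof}

\begin{corollary}
\label{corollary:three-two}
The quartic threefold \eqref{equation:three-two} is unirational over $\mathbb{Q}$.
\end{corollary}

\begin{proof}
The quadric $z_0^2+z_1^2+z_2^2=z_3^2+z_4^2$ contains the line $z_0-z_3=z_1-z_4=z_2=0$. The quartic contains the point $[3:5:8:7:7]$, for which the numbers $\mu_i$ are
$$
81,\ 625,\ 4096,\ -2401,\ -2401.
$$
If the sum over a subset vanishes, then so does the sum over its complement. Thus, it is enough to look at the subsets with one or two elements, and for them the sums are non-zero.
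\end{proof}

\begin{remark}
\label{remark:automatic}
Assumption (i) of Theorem~\ref{theorem:diagonal} often holds automatically. It always holds if $k$ is finite. If $k$ is a number field and $n\geqslant 5$, then by the Hasse--Minkowski theorem it holds provided that at each real place at least two of the $a_i$ are positive and at least two are negative. On the other hand, it fails over $\mathbb{Q}$ for the threefold $x_0^4+x_1^4+x_2^4+x_3^4=x_4^4$, and we do not know whether this threefold is unirational over $\mathbb{Q}$.
\end{remark}

\section{Unirationality of the quartic threefolds $X_H$}
\label{section:sums}

In this section we assume that $k=\mathbb{C}$. In this case ordinary points exist on every smooth quartic.

\begin{lemma}
\label{lemma:general-ordinary}
A general point of $X$ is ordinary.
\end{lemma}

\begin{proof}
Since $X$ is smooth, the partial derivatives of $F$ have no common zeros. Hence the Gauss map of $X$ is a finite morphism, and its differential at a general point $P\in X$ is injective. In the notation of Remark~\ref{remark:Hessian}, the kernel of this differential consists of the classes of those $y\in x^\perp$ for which the linear form $\Phi(x,x,y,\,\cdot\,)$ vanishes on $x^\perp$. Thus, it is the kernel of $f_2$, so that $f_2$ is non-degenerate.

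The lines on $X$ form finitely many irreducible families. Therefore, every line $L\subset X$ that passes through a general point $P$ is free, that is, its normal bundle $\mathcal{N}$ in $X$ is globally generated (see \cite[II.3.10 and II.3.11]{KollarBook}). One has
$$
\deg\mathcal{N}=-K_X\cdot L-2=n-4.
$$
For $n=3$ this shows that there are no such lines. For $n\geqslant 4$, the Zariski tangent space to $\Lambda_P$ at $L$ is $H^0(L,\mathcal{N}(-1))$. Its dimension equals $\deg\mathcal{N}$, because $\mathcal{N}$ is a sum of line bundles of non-negative degrees. Thus $\dim\Lambda_P\leqslant n-4$.
\end{proof}

If $F$ is a sum of $2n$ fourth powers, then the rank of $C$ is at most $2n$ by Lemma~\ref{lemma:powers}. If the rank of $C$ is at most $2n$, then $c(F)\leqslant n$ by Lemma~\ref{lemma:closed-field}, so that $X$ is unirational by Lemma~\ref{lemma:general-ordinary} and Corollary~\ref{corollary:criterion}. This proves Theorem~\ref{theorem:rank}. For $n=3$, we obtain Theorem~\ref{theorem:main}:

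\begin{corollary}
\label{corollary:XH}
Every smooth quartic threefold $X_H$ is unirational.
\end{corollary}

It remains to justify two assertions about the threefolds $X_H$ that were made in Section~\ref{section:intro}.

\begin{lemma}
\label{lemma:triple-points}
If $H$ is general, then no hyperplane section of $X_H$ has a point of multiplicity at least three. Every hyperplane section of the Fermat quartic threefold that has such a point is a cone over a smooth plane quartic curve.
\end{lemma}

\begin{proof}
Suppose that a hyperplane section of a smooth threefold $X_H$ has multiplicity at least three at a point $P=[x_0:\ldots:x_5]$. Then it is cut out by $\Pi_P$, and $f_2=0$. By Remark~\ref{remark:Hessian}, the form $h_x$ vanishes on a hyperplane, so that its rank is at most two. Note that $h_x$ is the restriction of $\sum x_i^2y_i^2$ to $H$. Let $m$ be the number of non-zero coordinates of $P$. Then $m\geqslant 2$ by \eqref{equation:six}.

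Suppose that $H$ is general. Then any five coordinates are linearly independent on $H$. Thus, the rank of $h_x$ equals $m$ if $m\leqslant 5$, and it is at least four if $m=6$. Hence $m=2$. But the fourfold \eqref{equation:six} has only finitely many points with two non-zero coordinates, and $H$ contains none of them.

Now suppose that $H$ is given by $x_5=0$. Then the rank of $h_x$ equals $m$, so that again $m=2$. We may assume that $P=[\zeta:1:0:0:0:0]$, where $\zeta^4=-1$. Then $\Pi_P$ is given in $H$ by $y_0=\zeta y_1$, and the section is the cone $y_2^4+y_3^4+y_4^4=0$.
\end{proof}

\begin{remark}
\label{remark:moduli}
If $H$ is general, then the restrictions $l_0,\ldots,l_5$ of the coordinates to $H$ give six points in linearly general position in the dual space $\P^4$. The forms $l_i^2$ are linearly independent, so that the map $\varepsilon$ from the proof of Lemma~\ref{lemma:powers} is surjective. Hence the kernel of $C$ is the space of quadrics through these six points, and these quadrics have no other common zeros. Thus $X_H$ determines the six points. Since the forms $l_i^4$ are linearly independent as well, only finitely many general hyperplanes give a threefold projectively equivalent to $X_H$. This shows that the threefolds $X_H$ depend on five moduli.
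\end{remark}

The proof of Corollary~\ref{corollary:criterion} uses the inequality $c(F)\leqslant n$ only to find rational points on the quadrics $Q_P$. We do not know whether there is a smooth complex quartic threefold with catalecticant form of rank at least seven for which the conic $Q_P$ at the generic point has a rational point.

\end{document}
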